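\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\supp}{supp}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathsf D}
\newcommand{\pD}{{}^p\mathsf D}
\newcommand{\N}{\mathsf N}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}

\title{Positivity of Plethystic Logarithms of Macdonald Partition Functions}
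\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider sums over tuples of partitions built from Dehn twist eigenvalues, Macdonald polynomials and Nekrasov factors. We prove that every coefficient of the normalized plethystic logarithm of such a sum is, up to an explicit sign, the character of a finite-dimensional representation. This proves the positivity conjecture of Hausel, Letellier and Rodriguez-Villegas for every rank, genus and number of punctures. It also gives positivity of refined BPS numbers for $K$-theoretic and elliptic instanton partition functions, and for refined Chern--Simons theory on circle bundles at large rank. The proof uses factorizable perverse coherent sheaves on configuration spaces of the plane.
\end{abstract}
\maketitle

\section{Introduction}

The action of $SL(2,\mathbb Z)$ on the double affine Hecke algebra \cite{Ch} is the algebraic origin of refined Chern--Simons theory \cite{AS}. The partition functions of that theory are sums over partitions, weighted by factors from the theory of Macdonald polynomials. Sums of the same shape compute $K$-theory characters of instanton moduli spaces. Arthamonov and Shakirov \cite{ArSh} connect one such character, that of the affine Laumon space, with an elliptic deformation of the modular action, and they end by asking for a homological meaning of the resulting invariants. The underlying problem is common to all these sums, with or without elliptic parameters: they are expected to encode dimensions of vector spaces, although nothing in their definition suggests it.

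The expectation is visible in a very small example. Let $T_\lambda$ be the eigenvalue of the Dehn twist on the Macdonald polynomial labelled by $\lambda$, and let $\N_\lambda$ be the hook product (\ref{eq:notation}). The plethystic logarithm of
\begin{equation*}
Z=\sum_\lambda \Lambda^{|\lambda|}\,\frac{T_\lambda^2}{\N_\lambda}
\qquad\text{is}\qquad
\Log Z=\frac{\Lambda-\Lambda^2+(q+t)\Lambda^3-\cdots}{(1-q)(1-t)} .
\end{equation*}
Almost all poles cancel, the signs alternate, and what remains are characters of $GL_2$. In physics the coefficients of such characters are called refined BPS numbers.

We prove that this pattern holds for the whole family (\ref{eq:Z}), in which one may use any number of partitions, any powers of the twist, any number of Macdonald polynomials, and any Nekrasov factors in the numerator or denominator. This is Theorem \ref{th:main}. It has three consequences.
\begin{enumerate}
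\item The polynomials $\mathbb H_{\boldsymbol\mu}(-z,w)$ of Hausel, Letellier and Rodriguez-Villegas have nonnegative coefficients, as conjectured in \cite{HRV} and \cite[Conjecture 1.2.1(i)]{HLRV}. In fact their generating functions are Schur positive, and so are the wild versions of \cite{HMW}.
\item The free energy of $U(r)$ instanton counting, in $K$-theory and for the elliptic genus, has coefficients of predetermined sign. This includes the refined Gopakumar--Vafa series of local $\mathbb P^1\times\mathbb P^1$ and local $\mathbb F_1$ \cite{IKV,CKK}.
\item The same is true of the chiral large $N$ free energy of refined Chern--Simons theory on circle bundles over surfaces, with one additional grading in positive genus.
\end{enumerate}

The closest earlier result is due to Mellit \cite{M1}, who proved that $\mathbb H_{\boldsymbol\mu}$ is a polynomial with integer coefficients. Certain one-variable specializations are known to be positive because they count Betti numbers \cite{HLRV,M2}; see \cite{SV} for recent progress on the pure part. The two-variable polynomial has been determined in special cases, such as rank two or genus one without punctures \cite{HRV,RW,CRV}. We know of no earlier proof of its positivity in general.

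Our argument combines several known ideas. The sums are Euler characteristics on Hilbert schemes by Haiman's theorem \cite{H1}, a point of view used in \cite{CDP,CRV}. Sheaves which factorize in the sense of \cite{BD} have Euler characteristics of plethystic exponential form, by a lemma of Okounkov \cite[\S5.3]{Ok}. That lemma takes place in $K$-theory and gives no information on signs. We carry out the induction in an abelian category of perverse sheaves in the sense of Deligne, Bezrukavnikov and Kashiwara \cite{AB,Ka}. Such sheaves arise from semismall maps, as Bezrukavnikov observed for the Springer resolution \cite{Be}; see also \cite{Du}. The new step is Theorem \ref{th:filtration}: every factorizable family of these sheaves degenerates to a free one, whose generators lie in a single cohomological degree for each number of points. It is a coherent counterpart of the integrality theorems of Donaldson--Thomas theory \cite{Ef,DM}.

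Section \ref{sec:prelim} fixes notation and defines the partition function. Sections \ref{sec:perverse} and \ref{sec:systems} develop the sheaf theory and make no reference to partitions or Hilbert schemes. Section \ref{sec:geometry} realizes the partition function by a factorization system and ends with the main theorem. The three consequences are derived in Section \ref{sec:relation}, and Section \ref{sec:conclusion} lists what is left open.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Plethystic exponent}
Put $\Exp[f]=\exp\sum_{k\ge1}\psi_k(f)/k$, where $\psi_k$ raises every variable to the $k$-th power, and let $\Log$ be the inverse operation. Both commute with the substitution of monomials for variables. If a graded super vector space $V$ has supercharacter $\sch V=f$, then $\Sym V$ has supercharacter $\Exp[f]$. Throughout,
\begin{equation*}
M=(1-q)(1-t),
\end{equation*}
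and a bar denotes the substitution $q,t\mapsto q^{-1},t^{-1}$.

\begin{definition}
An expression in $q,t$ and finite alphabets $\mathbf x_\alpha$ is \emph{positive} if it is the character of a finite-dimensional representation of $GL_2\times\prod_\alpha GL(\mathbf x_\alpha)$.
\end{definition}

For the expressions below, which are polynomial in the alphabets, this means a finite sum of terms $(qt)^a(q^b+q^{b-1}t+\dots+t^b)\prod_\alpha s_{\mu_\alpha}(\mathbf x_\alpha)$.

\subsection{Partitions and Hilbert schemes}
A box of a partition $\lambda$ has coordinates $i,j\geq0$, arm $a$ and leg $l$. Set
\begin{equation}
\label{eq:notation}
\begin{gathered}
B_\lambda=\sum_{\square\in\lambda}q^it^j,\qquad T_\lambda=\prod_{\square\in\lambda}q^it^j,\qquad
\N_\lambda=\prod_{\square\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1}),\\
D_\lambda=1-MB_\lambda,\qquad E_{\lambda\mu}=\frac{1-\overline D_\lambda D_\mu}{M}.
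\end{gathered}
\end{equation}
It is standard \cite{NY} that $E_{\lambda\mu}$ is a sum of $|\lambda|+|\mu|$ monomials with product $(qt)^{-|\lambda|}T_\mu/T_\lambda$, and that
\begin{equation}
\label{eq:E}
\overline E_{\lambda\mu}=qt\,E_{\mu\lambda},\qquad E_{\emptyset\mu}=B_\mu,\qquad
qt\,E_{\lambda\lambda}=\sum_{\square\in\lambda}\big(q^{a+1}t^{-l}+q^{-a}t^{l+1}\big).
\end{equation}
Thus $\Exp[-uE_{\lambda\mu}]$ is a Nekrasov factor and $\Exp[uE_{\lambda\mu}]$ is its inverse.

Let $GL_2$ act on the plane $\A=\C^2$ so that the coordinate functions have weights $q,t$. Let $H_n$ be the Hilbert scheme of $n$ points in $\A$. For a set $J$ with $n$ elements, the isospectral Hilbert scheme $X_J$ is the reduced fiber product of $H_n$ and $\A^J$ over $\Sym^n\A$. We use the following facts \cite[\S3]{H1}, \cite[\S3]{H2}.
\begin{enumerate}
\item[(H1)] $X_J$ is irreducible and Cohen--Macaulay of dimension $2n$. The map $X_J\to H_n$ is finite and flat, and is the quotient by $S_J$. The direct image $\mathcal P$ of $\cO_{X_J}$ is a vector bundle whose fiber at the monomial ideal $\lambda$ has Frobenius series $\widetilde H_\lambda(\mathbf x;q,t)$, the modified Macdonald polynomial.
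\item[(H2)] The map $X_J\to\A^J$ is projective, and its fiber over a configuration with $\ell$ distinct points has dimension $n-\ell$. If $J=J'\sqcup J''$, then over the locus where the points of $J'$ avoid those of $J''$, taking the union of subschemes identifies $X_{J'}\times X_{J''}$ with $X_J$.
\item[(H3)] The universal ideal $\cI$ on $H_n\times\A$ locally has a free resolution with two terms. Its derived fiber at $(\lambda,0)$ has character $D_\lambda$. At $\lambda$, the tautological bundle $\mathcal T$ has character $B_\lambda$ and the cotangent space has character $qtE_{\lambda\lambda}$.
\end{enumerate}

\subsection{The partition function}
Fix the following data:
\begin{itemize}
\item vertices $v=1,\dots,r$, each with an integer $p_v$;
\item finitely many finite alphabets $\mathbf x_\alpha$, each attached to a vertex $v(\alpha)$;
\item finitely many edges $e$, each with a source $e'$ and a target $e''$ in $\{0,1,\dots,r\}$, and a sign $\epsilon_e=\pm1$. Loops and multiple edges are allowed.
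\end{itemize}

\begin{definition}
With the convention $\lambda^0=\emptyset$, the partition function is the power series in variables $\Lambda_v,u_e$ given by
\begin{equation}
\label{eq:Z}
Z=\sum_{\lambda^1,\dots,\lambda^r}\ \prod_{v=1}^r\frac{\big((-1)^{p_v}\Lambda_v\big)^{|\lambda^v|}\,T_{\lambda^v}^{p_v}}{\N_{\lambda^v}}\
\prod_\alpha\widetilde H_{\lambda^{v(\alpha)}}(\mathbf x_\alpha)\ \prod_e\Exp\big[\epsilon_eu_eE_{\lambda^{e'}\lambda^{e''}}\big].
\end{equation}
\end{definition}

\section{Perverse Sheaves on Configuration Spaces}
\label{sec:perverse}

Let $G=GL_2\times G'$, where $G'$ is a reductive group acting trivially on all spaces. Sheaves are quasi-coherent, $G$-equivariant and $\mathbb Z/2$-graded, and open and closed subsets are $G$-stable. The parity is independent of the cohomological degree. Both enter the sign rule for permuting tensor factors, and tensor products over unordered finite sets are understood with this rule.

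\subsection{The t-structure}
For a nonempty finite set $I$, let $C_I=\A^I/\A$ be the vector space of configurations modulo translation. Let $\Delta_i\subset C_I$ be the closed set of configurations with at most $|I|-i$ distinct points. Then $\Delta_i=C_I$ for $i\le0$, $\Delta_{|I|-1}=\{0\}$, and $\Delta_i=\emptyset$ for $i\geq|I|$.

For a set partition $\pi$ of $I$, let $U_\pi\subset C_I$ be the open set where points in different blocks are distinct. Let $L_\pi$ be the subspace where the points in each block coincide. It is the kernel of the linear surjection $\mathrm{pr}_\pi:C_I\to\prod_{J\in\pi}C_J$. The intersection $U_\pi\cap U_{\pi'}$ is $U_{\pi\wedge\pi'}$, where $\pi\wedge\pi'$ is the common refinement. The sets $U_\pi$ with $|\pi|\geq2$ cover $C_I\setminus\{0\}$. For complexes $K_J$ on $C_J$ we write
\begin{equation*}
\boxtimes_\pi K_J:=\mathrm{pr}_\pi^*\big(\boxtimes_{J\in\pi}K_J\big).
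\end{equation*}

\begin{definition}
In the bounded derived category $\D$ of sheaves on an open subset of $C_I$, put
\begin{align*}
\pD^{\le0}&=\{K\mid \supp\cH^i(K)\subset\Delta_i\ \text{for all }i\},\\
\pD^{\ge0}&=\{K\mid R\Gamma_{\Delta_i}K\in\D^{\ge i}\ \text{for all }i\}.
\end{align*}
An object of $\pD^{\le0}\cap\pD^{\ge0}$ is \emph{perverse}. An object of $\D$ is \emph{coherent} if its cohomology sheaves are.
\end{definition}

The next lemma is the equivariant form of a construction in \cite{Ka}. We include the short proof.

\begin{lemma}
The pair $(\pD^{\le0},\pD^{\ge0})$ is a t-structure. In particular, perverse objects form an abelian category.
\end{lemma}
\begin{proof}
Stability under the appropriate shifts is clear. Every object of $\pD^{\le0}$ is an iterated extension of objects $F[-i]$, with $F$ a sheaf supported on $\Delta_i$. For $L\in\pD^{\ge1}$ we have $\Hom(F[-i],L)=\Hom(F[-i],R\Gamma_{\Delta_i}L)=0$.

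To truncate an object $K$, start from $K_0=\tau_{>0}K$. Suppose $K_{i-1}$ satisfies $R\Gamma_{\Delta_j}K_{i-1}\in\D^{>j}$ for all $j\le i-1$. Then $R\Gamma_{\Delta_i}K_{i-1}=R\Gamma_{\Delta_i}R\Gamma_{\Delta_{i-1}}K_{i-1}$ lies in $\D^{\ge i}$, and its $i$-th cohomology $F$ is a subsheaf of $\cH^i(R\Gamma_{\Delta_{i-1}}K_{i-1})$. Let $K_i$ be the cone of $F[-i]\to K_{i-1}$. For $j\le i$ there is a triangle
\begin{equation*}
F[-i]\to R\Gamma_{\Delta_j}K_{i-1}\to R\Gamma_{\Delta_j}K_i .
\end{equation*}
Its last term lies in $\D^{>j}$. For $j\le i-2$ this holds by degree. For $j=i-1$ and $j=i$ it holds because the first map is injective, respectively bijective, on $\cH^i$.

Hence $K_{|I|-1}\in\pD^{\ge1}$. The cocone of $K\to K_{|I|-1}$ is an iterated extension of $\tau_{\le0}K$ and the objects $F[-i]$, so it lies in $\pD^{\le0}$.
\end{proof}

\subsection{Products and gluing}

\begin{lemma}
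\label{lem:formal}
\begin{enumerate}
\item[(a)] Restriction along an open embedding $j$ is exact on perverse objects. It has a right adjoint ${}^pj_*$, which commutes with restriction to open subsets.
\item[(b)] Morphisms of perverse objects glue uniquely along finite open covers.
\item[(c)] The functor $(K_J)\mapsto(\boxtimes_\pi K_J)|_{U_\pi}$ takes perverse objects to perverse objects and is exact in each argument.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both conditions in the definition are local, so restriction is t-exact. The functor $Rj_*$ commutes with $R\Gamma_{\Delta_i}$ and hence preserves $\pD^{\ge0}$. Take ${}^pj_*={}^p\cH^0Rj_*$ and use open base change.

(b) For two open sets, use the Mayer--Vietoris sequence for $\Hom$ and the vanishing of $\Hom(K,L[-1])$ for perverse $K,L$ on the intersection. The general case follows by induction.

(c) On $U_\pi$ the number of distinct points is additive over the blocks. So for $i\geq 0$ the set $\Delta_i\cap U_\pi$ is the union of the preimages of the products $\prod_J\Delta_{i_J}$ with $i_J\geq0$ and $\sum i_J=i$. The support condition now follows from the K\"unneth formula. Since $\mathrm{pr}_\pi$ is flat, the local cohomology of $\boxtimes_\pi K_J$ along one such preimage is $\boxtimes_\pi R\Gamma_{\Delta_{i_J}}K_J$, which lies in $\D^{\ge i}$. This bound passes to finite unions of closed sets by the triangle
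\begin{equation*}
R\Gamma_YK\to R\Gamma_{Y\cup Y'}K\to Rj_*j^*R\Gamma_{Y'}K,
\end{equation*}
where $j$ is the inclusion of the complement of $Y$. Finally, a triangulated functor which preserves hearts is exact on them.
\end{proof}

\begin{lemma}
\label{lem:glue}
Let $K$ be perverse on $C_I$. Suppose we are given subobjects $K^\pi\subset K|_{U_\pi}$ for $|\pi|\ge2$ which agree on overlaps. Let $j_\pi:U_\pi\to C_I$ be the inclusions, and put
\begin{equation*}
K'=\ker\Big(K\to\bigoplus_{|\pi|\ge2}{}^pj_{\pi*}\big(K|_{U_\pi}/K^\pi\big)\Big).
\end{equation*}
Then $K'|_{U_\pi}=K^\pi$, and $K/K'$ has no nonzero subobject supported at $0$.
\end{lemma}
\begin{proof}
Restrict the map to $U_\sigma$ using Lemma \ref{lem:formal}(a). Its component with $\pi=\sigma$ has kernel $K^\sigma$. Every other component kills $K^\sigma$ by adjunction, because $K^\sigma$ and $K^\pi$ agree on $U_\sigma\cap U_\pi$. This proves the first claim. By adjunction, an object supported at $0$ has no nonzero map to the direct sum, which proves the second.
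\end{proof}

\subsection{Extension across the origin}
Let $m=|I|-1\geq1$ and let $j:U=C_I\setminus\{0\}\to C_I$ be the inclusion. Every perverse $K$ satisfies $K\in\D^{\le m}$ and $R\Gamma_0K\in\D^{\ge m}$. Consequently:
\begin{equation}
\label{eq:point}
\text{a perverse object supported at $0$ has the form $V[-m]$, with $V$ a sheaf.}
\end{equation}
Conversely, $V[-m]$ is perverse for every sheaf $V$ supported at $0$. Statement (\ref{eq:point}) is the source of all the signs in this paper.

\begin{lemma}
\label{lem:origin}
Let $S$ and $K$ be perverse on $C_I$. Assume that $S\in\D^{\le m-1}$, that $R\Gamma_0S\in\D^{\ge m+1}$, and that $K$ has no nonzero subobject supported at $0$. Then every isomorphism $S|_U\to K|_U$ extends uniquely to a morphism $S\to K$. This morphism is injective, and its cokernel is supported at $0$.
\end{lemma}
\begin{proof}
If $V=\cH^m(R\Gamma_0K)$ were nonzero, the canonical map $V[-m]\to K$ would be nonzero and its image would be supported at $0$. Hence $R\Gamma_0K\in\D^{\ge m+1}$. It follows that $\Hom(S,R\Gamma_0K)=\Hom(S,R\Gamma_0K[1])=0$, and the triangle $R\Gamma_0K\to K\to Rj_*j^*K$ gives $\Hom(S,K)=\Hom(S|_U,K|_U)$.

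The kernel and cokernel of the extended morphism vanish on $U$. The kernel has the form $V'[-m]$ by (\ref{eq:point}). It is zero because $\Hom(V'[-m],S)=\Hom(V'[-m],R\Gamma_0S)=0$.
\end{proof}

\section{Factorization Systems}
\label{sec:systems}

\subsection{Definition and free systems}

\begin{definition}
A \emph{factorization system} consists of a coherent perverse object $\G_I$ on $C_I$ for every nonempty finite set $I$, functorial under bijections, together with isomorphisms
\begin{equation*}
\phi_\pi:\G_I|_{U_\pi}\to(\boxtimes_\pi\G_J)|_{U_\pi}
\end{equation*}
for all set partitions $\pi$ of $I$. We require that they be compatible with bijections, that $\phi_{\{I\}}$ be the identity, and that $\phi_\sigma=(\boxtimes_\pi\phi_{\sigma|J})\circ\phi_\pi$ on $U_\sigma$ whenever $\sigma$ refines $\pi$.
\end{definition}

Suppose we are given, functorially under bijections, a finite length sheaf $V_I$ supported at $0\in C_I$ for each $I$. Define
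\begin{equation}
\label{eq:free}
\cS_\pi=\boxtimes_\pi V_J[1-|J|],\qquad \cS_I=\bigoplus_\pi\cS_\pi .
\end{equation}
The summand $\cS_\pi$ is supported on $L_\pi$, so it vanishes on $U_\sigma$ unless $\pi$ refines $\sigma$. This gives tautological isomorphisms $\phi_\sigma$ for $\cS$. By the next lemma $\cS$ is a factorization system, which we call the \emph{free system} on $V$.

\begin{lemma}
\label{lem:free}
Each $\cS_\pi$ is coherent and perverse. If $|\pi|\ge2$ and $m=|I|-1$, then $\cS_\pi\in\D^{\le m-1}$ and $R\Gamma_0\cS_\pi\in\D^{\ge m+1}$.
\end{lemma}
\begin{proof}
Put $c=|I|-|\pi|$. Then $\cS_\pi$ is a sheaf placed in degree $c$. Forgetting equivariance, it is an iterated extension of copies of $\cO_{L_\pi}$, and $L_\pi\subset\Delta_c$. For $c\le i\le m$ the set $\Delta_i\cap L_\pi$ has codimension $2(i-c)$ in $L_\pi$, so $R\Gamma_{\Delta_i}\cS_\pi\in\D^{\ge 2i-c}$. This proves perversity. If $|\pi|\ge2$ then $c\le m-1$, and the case $i=m$ gives the last assertion.
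\end{proof}

\subsection{Degeneration to a free system}
By a filtration we mean an increasing family of perverse subobjects $W_\gamma$, $\gamma\in\mathbb Q$, which is zero for $\gamma\ll0$, is everything for $\gamma\gg0$, and is right continuous with finitely many jumps. By Lemma \ref{lem:formal}(c), filtrations of objects $K_J$ induce a product filtration of $(\boxtimes_\pi K_J)|_{U_\pi}$, whose associated graded is $(\boxtimes_\pi\gr K_J)|_{U_\pi}$.

\begin{theorem}
\label{th:filtration}
Let $\G$ be a factorization system. There exist filtrations of the objects $\G_I$, $\mathbb Q$-graded finite length sheaves $V_I$ supported at $0\in C_I$, and graded isomorphisms $\theta_I:\gr\G_I\to\cS_I$ with the free system on $V$, such that:
\begin{enumerate}
\item[(i)] all these data are compatible with bijections;
\item[(ii)] each $\phi_\pi$ identifies the filtration of $\G_I|_{U_\pi}$ with the product filtration;
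\item[(iii)] the maps $\theta$ carry $\gr\phi_\pi$ to the tautological isomorphism for $\cS$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on $|I|$. If $|I|=1$, then $C_I$ is a point, and we take $V_I=\G_I$ placed in filtration degree $0$. Let $m=|I|-1\geq1$, and assume that the data exist for all smaller sets. Then $\cS'=\bigoplus_{|\pi|\ge2}\cS_\pi$ is already defined as a graded object on $C_I$.

\emph{Step 1: gluing.} For $|\pi|\ge2$, use $\phi_\pi$ to transport the product filtration to a filtration $W^\pi$ of $\G_I|_{U_\pi}$. The maps $\theta_J$ for $J\in\pi$ give an isomorphism
\begin{equation*}
\psi_\pi:\gr^{W^\pi}\big(\G_I|_{U_\pi}\big)\to\cS'|_{U_\pi}.
\end{equation*}
Suppose $\sigma$ refines $\pi$. By (ii) and (iii) for the blocks of $\pi$, and by the compatibility of $\phi_\sigma$ with $\phi_\pi$, the pair $(W^\pi,\psi_\pi)$ restricts on $U_\sigma$ to $(W^\sigma,\psi_\sigma)$. So these pairs agree on all overlaps.

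Let $\gamma_1<\dots<\gamma_s$ be the degrees occurring in $\cS'$, and put $\gamma_0=\gamma_1-1$. (If $\cS'=0$, take $s=0$ and $\gamma_0=0$.) Apply Lemma \ref{lem:glue} to the subobjects $W^\pi_{\gamma_a}$ for each $a$. We obtain a chain
\begin{equation*}
F_0\subset F_1\subset\dots\subset F_s=\G_I,\qquad F_a|_{U_\pi}=W_{\gamma_a}^\pi .
\end{equation*}
Here $F_0$ is supported at $0$. For $a\geq1$ the quotient $F_a/F_{a-1}$ lies in $\G_I/F_{a-1}$, so it has no nonzero subobject supported at $0$. By Lemma \ref{lem:formal}(b), the maps $\psi_\pi$ glue to an isomorphism of $F_a/F_{a-1}$ with $\cS'_{\gamma_a}$ over $C_I\setminus\{0\}$.

\emph{Step 2: the new generators.} Lemmas \ref{lem:origin} and \ref{lem:free}, together with (\ref{eq:point}), give canonical exact sequences
\begin{equation*}
0\to\cS'_{\gamma_a}\to F_a/F_{a-1}\to V_a[-m]\to0\qquad(1\le a\le s),
\end{equation*}
and $F_0=V_0[-m]$. All the $V_a$ are sheaves supported at $0$. Let $F_a'\subset F_a$ be the preimage of $\cS'_{\gamma_a}$. Choose a positive $\varepsilon\in\mathbb Q$, depending only on $|I|$, smaller than all the gaps between the $\gamma_a$. Filter $\G_I$ by the chain
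\begin{equation}
\label{eq:chain}
F_0\subset F_1'\subset F_1\subset\dots\subset F_s'\subset F_s,
\end{equation}
with jumps at $\gamma_0,\ \gamma_1,\ \gamma_1+\varepsilon,\ \dots,\ \gamma_s,\ \gamma_s+\varepsilon$ respectively. Put $V_I=\bigoplus_aV_a$, with $V_0$ in degree $\gamma_0$ and $V_a$ in degree $\gamma_a+\varepsilon$ for $a\ge1$. Then $\gr\G_I=\cS'\oplus V_I[-m]=\cS_I$, and this defines $\theta_I$.

Away from $0$ we have $F_0=0$ and $F_a'=F_a$, so (ii) and (iii) hold by Step 1. Every construction was canonical, so (i) holds.

\emph{Step 3: finiteness.} We descend the chain (\ref{eq:chain}), starting from the coherent object $F_s$. Suppose $F_a$ is coherent. Since $F_a'\in\D^{\le m}$, the map $\cH^m(F_a)\to V_a$ is surjective. So $V_a$ is coherent, and therefore $F_a'$ is coherent. As $\cS'_{\gamma_a}$ is coherent, so is $F_{a-1}$. Thus every $V_a$, including $V_0$, is coherent and supported at $0$, hence of finite length.
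\end{proof}

\subsection{Characters}
Write $\G_n$ and $V_n$ for the objects attached to $I=\{1,\dots,n\}$. They carry actions of $S_n$. For a coherent object $K$ on $C_I$ with such an action, put
\begin{equation*}
\chi(K)=\sum_i(-1)^i\sch\,\Gamma\big(C_I,\cH^i(K)\big)^{S_n}.
\end{equation*}
This is a series with finitely many terms in each total degree in $q,t$, and it is additive in equivariant exact sequences of perverse objects.

\begin{corollary}
\label{cor:character}
For every factorization system, with $V_n$ as in Theorem \ref{th:filtration},
\begin{equation*}
1+\sum_{n\ge1}\frac{\chi(\G_n)}{M}\,s^n=\Exp\Big[\frac1M\sum_{n\ge1}(-1)^{n-1}\sch\big(V_n^{S_n}\big)\,s^n\Big].
\end{equation*}
\end{corollary}
\begin{proof}
By Theorem \ref{th:filtration} we have $\chi(\G_n)=\chi(\cS_n)$. The barycenter gives an $S_I$-equivariant splitting $\A^I=C_I\times\A$, so dividing by $M$ amounts to pulling back to $\A^I$. The sections of the pullback of $\cS_\pi$ are $\bigotimes_{J\in\pi}\big(V_J[1-|J|]\otimes\C[\A]\big)$. Summing over $\pi$ and $n$ and taking invariants gives the symmetric algebra of $\bigoplus_nV_n^{S_n}[1-n]\otimes\C[\A]$.
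\end{proof}

\section{Geometric Realization of the Partition Function}
\label{sec:geometry}

\subsection{The system attached to $Z$}
Let $G'$ be the product of the groups $GL(\mathbf x_\alpha)$ and a torus with characters $\Lambda_v,u_e$. Let $\ell_v$ be an even line of weight $\Lambda_v$. Let $\ell_e$ be a line of weight $u_e$, odd if $\epsilon_e=1$ and even if $\epsilon_e=-1$. Thus $\sch\ell_e=-\epsilon_eu_e$.

A \emph{coloring} $c$ of a finite set $I$ assigns to each element either a vertex $v\geq1$ or an edge $e$. Write $I_v$ and $I_e$ for the color classes, and $n_v$ and $k_e$ for their sizes. Put
\begin{equation*}
\widetilde Y_c=\prod_vX_{I_v}\times\prod_e\A^{I_e}\longrightarrow\A^I .
\end{equation*}
So points colored by a vertex form a Hilbert scheme, while points colored by an edge move freely. This variety carries the following objects.
\begin{itemize}
\item The line bundles $\det\mathcal T_v$, pulled back from $H_{n_v}$ and given parity $n_v$.
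\item The even vector bundles $\mathcal P_\alpha=(\mathcal P\otimes R_\alpha^{\otimes n})^{S_n}$, pulled back from $H_n$ with $n=n_{v(\alpha)}$. Here $R_\alpha$ is the defining representation of $GL(\mathbf x_\alpha)$.
\item For $i\in I_e$ and a vertex $v$, the pullback $\cI_{v,i}$ of $\cI$ along the map to $H_{n_v}\times\A$ given by the $v$-th subscheme and the $i$-th point. This map is flat, so $\cI_{v,i}$ is an ideal sheaf. We set $\cI_{0,i}=\cO$.
\end{itemize}
With derived duals and derived tensor products, define
\begin{equation*}
\cF_c=\bigotimes_v\Big(\ell_v^{\otimes I_v}\otimes(\det\mathcal T_v)^{p_v}\Big)\otimes\bigotimes_\alpha\mathcal P_\alpha\otimes\bigotimes_e\bigotimes_{i\in I_e}\big(\ell_e\otimes\cI_{e',i}^\vee\otimes\cI_{e'',i}\big).
\end{equation*}
Everything here is equivariant for translations. Hence $\cF_c$ descends to $Y_c=\widetilde Y_c/\A$, where $\widetilde Y_c\cong Y_c\times\A$. By (H1) and (H2), $Y_c$ is an irreducible Cohen--Macaulay variety of dimension $\dim C_I$ with a projective map $\rho:Y_c\to C_I$. Put
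\begin{equation*}
\G_I=\bigoplus_cR\rho_*\cF_c .
\end{equation*}
This is a finite sum of coherent objects, functorial under bijections.

\begin{lemma}
There are isomorphisms $\phi_\pi$ for the objects $\G_I$, compatible with bijections and refinements.
\end{lemma}
\begin{proof}
A coloring of $I$ is the same as a coloring of each block of $\pi$. By (H2), over $U_\pi$ the variety $Y_c$ is the base change of $\prod_JY_{c|J}$ along $\mathrm{pr}_\pi$. We compare the factors of $\cF_c$ over $U_\pi$.

The bundle $\mathcal T_v$ is the direct sum of the tautological bundles of the blocks. So $\det\mathcal T_v$ is the product of their determinants, and by our choice of parity this is independent of the order of the blocks. By (H2), the bundle $\mathcal P$ is induced from the product of the corresponding bundles of the blocks, so $\mathcal P_\alpha$ is the product of the bundles $\mathcal P_\alpha$ of the blocks. If $i$ lies in the block $J$, then the $i$-th point avoids the subschemes of all other blocks, so $\cI_{v,i}$ is equal to the ideal defined by $J$ alone.

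Thus $\cF_c$ is the external product of the $\cF_{c|J}$ over $U_\pi$. These identifications are canonical and transitive under refinement. The K\"unneth formula and flat base change now give $\phi_\pi$.
\end{proof}

\begin{proposition}
\label{prop:perverse}
The objects $\G_I$ are perverse, and so form a factorization system.
\end{proposition}
\begin{proof}
Fix $c$. The space $C_I$ is stratified by the sets $\Sigma_\pi=L_\pi\cap U_\pi$. The stratum $\Sigma_\pi$ is closed in $U_\pi$ and has codimension $2d$, where $d=|I|-|\pi|$. The set $\Delta_i$ is the union of the strata with $d\geq i$.

Call a block of $\pi$ \emph{occupied} if it contains a point colored by a vertex. For such a block $J$, let $n_J$ and $k_J$ be the numbers of its points colored by vertices and by edges. Summing over occupied blocks, put
\begin{equation*}
f=\sum_J(n_J-1),\qquad k=\sum_Jk_J,\qquad\text{so that}\qquad f+k\le d .
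\end{equation*}
By (H2), the fibers of $\rho$ over $\Sigma_\pi$ have dimension at most $f$. By (H3), each factor $\cI_{e',i}^\vee\otimes\cI_{e'',i}$ is locally a complex of vector bundles in degrees $[-1,1]$. Over $U_\pi$ this factor is trivial if the block of $i$ is not occupied. Hence, over $U_\pi$, the complex $\cF_c$ is locally a complex of vector bundles in degrees $[-k,k]$.

It follows that $\cH^i(R\rho_*\cF_c)$ vanishes at the points of $\Sigma_\pi$ when $i>f+k$, and in particular when $i>d$. This is the support condition.

The preimage $\rho^{-1}(\Sigma_\pi)$ has codimension at least $2d-f$ in the Cohen--Macaulay variety $Y_c$. So the local cohomology of $\cF_c$ along it lies in degrees at least $2d-f-k\geq d$. Applying $R\rho_*$, the same bound holds for the local cohomology of $R\rho_*\cF_c$ along $\Sigma_\pi$. Finally, $R\Gamma_{\Delta_i}R\rho_*\cF_c$ is an iterated extension of the derived direct images of these complexes, over the strata with $d\geq i$. It therefore lies in $\D^{\geq i}$.
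\end{proof}

\subsection{The character and the main theorem}

\begin{lemma}
\label{lem:localization}
For this system,
\begin{equation*}
1+\sum_{n\geq1}\frac{\chi(\G_n)}M=Z\cdot\Exp\Big[-\frac1M\sum_e\epsilon_eu_e\Big].
\end{equation*}
\end{lemma}
\begin{proof}
The colorings with given sizes $\mathbf n=(n_v)$ and $\mathbf k=(k_e)$ form a single orbit of the symmetric group. Their contribution is the Euler characteristic of one $\cF_c$ on $\widetilde Y_c$, after taking invariants of $\prod_vS_{n_v}\times\prod_eS_{k_e}$.

The complex $\cF_c$ is pulled back from the smooth variety $\prod_vH_{n_v}\times\prod_e\A^{k_e}$. By (H1), taking invariants of $\prod_vS_{n_v}$ replaces $\widetilde Y_c$ by this variety. Now apply the torus localization formula, equivariantly for $\prod_eS_{k_e}$. The fixed points are tuples of monomial ideals $\lambda^v$, with all free points at the origin.

By (H1) and (H3), the vertices and alphabets contribute the first two products in (\ref{eq:Z}). An edge $e$ contributes the $k_e$-th tensor power, with its permutation action, of a virtual super vector space with supercharacter
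\begin{equation*}
-\epsilon_eu_e\,\frac{\overline D_{\lambda^{e'}}D_{\lambda^{e''}}}M=-\frac{\epsilon_eu_e}M+\epsilon_eu_eE_{\lambda^{e'}\lambda^{e''}} .
\end{equation*}
Taking $S_{k_e}$-invariants and summing over $k_e$ gives the plethystic exponent of this expression.
\end{proof}

\begin{theorem}
\label{th:main}
For every choice of data and every $\mathbf n\neq0$, the coefficient of $\prod_v\Lambda_v^{n_v}\prod_eu_e^{k_e}$ in $M\Log Z$ equals
\begin{equation}
\label{eq:sign}
(-1)^{|\mathbf n|-1+\sum_vp_vn_v}\ \prod_e\epsilon_e^{k_e}\ \cdot\ \mathbb B_{\mathbf n,\mathbf k},
\end{equation}
where $\mathbb B_{\mathbf n,\mathbf k}$ is positive.
\end{theorem}
\begin{proof}
Combine Proposition \ref{prop:perverse}, Corollary \ref{cor:character} and Lemma \ref{lem:localization}. We may set $s=1$, because $\G_n$ and $V_n$ have total degree $n$ in the variables $\Lambda_v,u_e$. The extra factor in Lemma \ref{lem:localization} affects only the terms of the logarithm with $\mathbf n=0$.

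So the coefficient in question is $(-1)^{n-1}$ times the supercharacter of the $(\mathbf n,\mathbf k)$-weight space of $V_n^{S_n}$, where $n=|\mathbf n|+|\mathbf k|$. This weight space is a finite-dimensional representation of $GL_2\times\prod_\alpha GL(\mathbf x_\alpha)$, and we let $\mathbb B_{\mathbf n,\mathbf k}$ be its character.

The summand of $\G_n$ of weight $(\mathbf n,\mathbf k)$ has pure parity $\sum_vp_vn_v+\sum_{\epsilon_e=1}k_e$, and so do its subquotients. Adding $n-1$ to this parity gives the sign in (\ref{eq:sign}).
\end{proof}

\section{Relation to Character Varieties and Gauge Theory}
\label{sec:relation}

\subsection{Character varieties}
For integers $g,k\geq0$ and $p$, put
\begin{equation*}
\Omega=\sum_\lambda\Lambda^{|\lambda|}\prod_{\square\in\lambda}\frac{(-z^{2a}w^{2l})^p\,(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\ \prod_{\alpha=1}^k\widetilde H_\lambda(\mathbf x_\alpha;z^2,w^2),
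\end{equation*}
and define $\mathbb H_n(z,w)$ by $(z^2-1)(1-w^2)\Log\Omega=\sum_n\mathbb H_n\Lambda^n$. For $p=0$, the coefficient $\mathbb H_{\boldsymbol\mu}$ of the monomial $\mathbf x_1^{\mu^1}\cdots\mathbf x_k^{\mu^k}$ in $\mathbb H_n$ is the function of \cite{HLRV}. It conjecturally gives the mixed Hodge polynomial of the generic $GL_n$ character variety $\mathcal M_{\boldsymbol\mu}$ of a genus $g$ surface with $k$ punctures. The case $k=0$ is that of \cite{HRV}, and $p>0$ is that of \cite{HMW}.

\begin{corollary}
\label{cor:HLRV}
The function $(-1)^{pn}\,\mathbb H_n(-z,w)$ is a finite sum of terms
\begin{equation*}
(zw)^a\big(z^{2b}+z^{2b-2}w^2+\dots+w^{2b}\big)\,s_{\nu^1}(\mathbf x_1)\cdots s_{\nu^k}(\mathbf x_k).
\end{equation*}
In particular, every $\mathbb H_{\boldsymbol\mu}(-z,w)$ has nonnegative integer coefficients.
\end{corollary}
\begin{proof}
Put $q=z^2$, $t=w^2$ and $n=|\lambda|$. By (\ref{eq:E}) and the identity $\prod_\square q^at^l=T_\lambda$,
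\begin{align*}
\prod_\square(z^{2a+1}-w^{2l+1})^2&=(-zw)^n\,T_\lambda\Exp[-zwE_{\lambda\lambda}],\\
\prod_\square(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})&=(-1)^n\,T_\lambda\N_\lambda .
\end{align*}
So $\Omega$ is the series (\ref{eq:Z}) for one vertex with $p_1=g-1+p$, with $k$ alphabets and $g$ loops of sign $-1$, evaluated at $\Lambda_1=(zw)^g\Lambda$ and $u_e=zw$. The substitution is legitimate because the coefficient of each power of $\Lambda_1$ is a polynomial in the $u_e$. Theorem \ref{th:main} gives
\begin{equation*}
\mathbb H_n(z,w)=(-1)^{pn}\sum_{\mathbf k}(-zw)^{gn+|\mathbf k|}\,\mathbb B_{n,\mathbf k}(z^2,w^2),
\end{equation*}
and the claim follows on replacing $z$ by $-z$.
\end{proof}

\begin{remark}
Conjecture 1.2.1(i) of \cite{HLRV} also asserts that $\mathbb H_{\boldsymbol\mu}$ is a polynomial, which is proved in \cite{M1}, and that its degree in each variable is $d=\dim\mathcal M_{\boldsymbol\mu}$. The last assertion now follows whenever $\mathcal M_{\boldsymbol\mu}\neq\emptyset$. By \cite{M2}, $w^d\,\mathbb H_{\boldsymbol\mu}(-1,w)$ is the compactly supported Poincar\'e polynomial of $\mathcal M_{\boldsymbol\mu}$, so it has degree $2d$. By Corollary \ref{cor:HLRV}, no terms of $\mathbb H_{\boldsymbol\mu}(-z,w)$ cancel at $z=1$, and this polynomial is symmetric in $z,w$.
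\end{remark}

\subsection{Instanton partition functions}
The cotangent space of the rank $r$ instanton moduli space at a fixed point $\vec\lambda$ has character
\begin{equation*}
\mathcal C_{\vec\lambda}=qt\sum_{i,j}\frac{a_j}{a_i}E_{\lambda^i\lambda^j},
\end{equation*}
where $a_1,\dots,a_r$ are the framing weights \cite{NY}. Products over $\xi\in\mathcal C_{\vec\lambda}$ run over its monomials, with multiplicity. For $\kappa\in\mathbb Z$ and $\vartheta(\xi)=\prod_{j\geq0}(1-\mathfrak p^j\xi)(1-\mathfrak p^{j+1}/\xi)$, put
\begin{equation*}
Z^\kappa=\sum_{\vec\lambda}\frac{((-1)^\kappa\Lambda)^{|\vec\lambda|}\prod_iT_{\lambda^i}^\kappa}{\prod_{\xi\in\mathcal C_{\vec\lambda}}(1-\xi)},\qquad
Z^{\rm ell}=\sum_{\vec\lambda}\Lambda^{|\vec\lambda|}\prod_{\xi\in\mathcal C_{\vec\lambda}}\frac{\vartheta(m\xi)}{\vartheta(\xi)} .
\end{equation*}
We expand both in $Q_i=a_{i+1}/a_i$ for $1\le i<r$, and the second also in $Q_r=\mathfrak p/(Q_1\cdots Q_{r-1})$. The first is the Nekrasov function at Chern--Simons level $\kappa$. The second is the elliptic genus. At $\mathfrak p=0$ it is the $\chi_y$ genus, whose orbifold version is the affine Laumon character appearing in \cite{ArSh}.

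\begin{corollary}
Let $n\geq1$. The coefficient of $\Lambda^nQ^{\mathbf d}$ in $M\Log Z^\kappa$ is $-(-1)^{(r+\kappa)n}$ times a positive expression. The coefficient of $\Lambda^nQ^{\mathbf d}m^b$ in $M\Log Z^{\rm ell}$ is $-(-1)^{rn+b}$ times a positive expression.
\end{corollary}
\begin{proof}
Let $i<j$, and write $Q=a_j/a_i$, $E=E_{\lambda^i\lambda^j}$ and $n_i=|\lambda^i|$. By (\ref{eq:E}), the pairs $(i,j)$ and $(j,i)$ contribute $qtQE+Q^{-1}\overline E$ to $\mathcal C_{\vec\lambda}$. Their contribution to $Z^\kappa$ is therefore
\begin{equation*}
(-Q)^{n_i+n_j}(qt)^{-n_i}\,\frac{T_{\lambda^j}}{T_{\lambda^i}}\,\Exp\big[(1+qt)QE\big].
\end{equation*}
The diagonal pairs give $1/\prod_i\N_{\lambda^i}$. So $Z^\kappa$ is a specialization of (\ref{eq:Z}) with $p_i=\kappa+2i-r-1$ and all $\epsilon_e=1$. Here each $\Lambda_i/\Lambda$ and each $u_e$ is a monomial in $qt$ and the $Q$'s. The sign (\ref{eq:sign}) is $(-1)^{n-1+(\kappa+r-1)n}$, as claimed.

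In $Z^{\rm ell}$, exactly $(r-1)|\vec\lambda|$ of the weights $\xi$ have negative degree in the $Q$'s. For these, write
\begin{equation*}
\frac{1-m\xi}{1-\xi}=m\,\frac{1-m^{-1}\xi^{-1}}{1-\xi^{-1}} .
\end{equation*}
Apart from $1/\prod_i\N_{\lambda^i}$, all factors now group into edge factors by (\ref{eq:E}), with $p_i=0$ and $\Lambda_i=m^{r-1}\Lambda$. Numerators give edges of sign $-1$, whose weights contain $m^{\pm1}$. Denominators give edges of sign $+1$, whose weights do not contain $m$. The only edges of degree zero in the $Q$'s are $r$ loops of sign $-1$, whose factors are polynomials. Only finitely many of the other edges affect a given $Q^{\mathbf d}$. So Theorem \ref{th:main} applies, with $\sum_{\epsilon_e=-1}k_e\equiv b-(r-1)n \pmod 2$.
\end{proof}

For $r=2$ and $\kappa=0,1$ the first statement concerns local $\mathbb P^1\times\mathbb P^1$ and local $\mathbb F_1$, as computed by the refined vertex \cite{IKV}. It gives the sign pattern seen in the tables of \cite{CKK}, and the decomposition into left spins with nonnegative multiplicities. We do not prove the further decomposition into right spins.

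\subsection{Refined Chern--Simons theory}
Consider a circle bundle of degree $\pm p$ over a surface of genus $g$. In the $U(N)$ theory of \cite{AS}, the term of the partition function labelled by $\lambda$ is a power of the twist times $\big(P_\lambda(t^\rho)^2/\langle P_\lambda,P_\lambda\rangle\big)^{1-g}$. Insert Macdonald's evaluation and norm formulas \cite[VI.6, VI.9]{Mac}, replace $t$ by $t^{-1}$, and treat $Q=t^{-N}$ as a free variable. Up to a factor depending only on $|\lambda|$, one obtains the terms at $u=1$ of
\begin{equation*}
Z^{g,p}=\sum_\lambda\Lambda^{|\lambda|}\big((-1)^{|\lambda|}T_\lambda\big)^{g-1+p}\,
\frac{\Exp\big[(g-1)(1+qt)QB_\lambda-g\,u\,qtE_{\lambda\lambda}\big]}{\N_\lambda}.
\end{equation*}
The sum over all partitions is the chiral large $N$ partition function; compare \cite{ASc}.

\begin{corollary}
For $n\geq1$, the coefficient of $\Lambda^nQ^du^j$ in $M\Log Z^{g,p}$ is a positive expression multiplied by $-(-1)^{pn+d}$ if $g=0$, and by $-(-1)^{(g+p)n+j}$ if $g\geq1$.
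\end{corollary}
\begin{proof}
Apply Theorem \ref{th:main} to one vertex with $p_1=g-1+p$. Take $g$ loops of sign $-1$ and weight $qtu$. From $0$ to $1$, take $|g-1|$ edges of weight $Q$ and $|g-1|$ edges of weight $qtQ$, all with the sign of $g-1$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that the free energy of every partition function (\ref{eq:Z}) is, up to explicit signs, the character of a family of finite-dimensional spaces. These spaces are the generators of a free factorization system, and they are constructed from Hilbert schemes of points alone. Three problems remain open.

\paragraph{\textbf{Relation to mixed Hodge polynomials.}} Corollary \ref{cor:HLRV} attaches a graded vector space to each $\mathbb H_{\boldsymbol\mu}$, but does not identify it with the cohomology of $\mathcal M_{\boldsymbol\mu}$. So the formula for mixed Hodge polynomials conjectured in \cite{HLRV} is not proved here. By \cite{M2} the two spaces have the same dimension, and it is natural to look for a map between them.

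\paragraph{\textbf{Relation to knot theory.}} Our results cover circle bundles, but not Seifert manifolds with exceptional fibers or general torus knots. For torus knots, positivity of the plethystic logarithm was proposed by Kameyama and Nawata \cite{KN}. Corollary \ref{cor:character} would give a statement of this kind from any factorization system whose character is the generating function of the colored invariants.

\paragraph{\textbf{Relation to affine Laumon space.}} The elliptic deformation of \cite{ArSh} involves the orbifold version of the instanton sum, to which Theorem \ref{th:main} does not apply. There, some points are confined to a line, and strata of odd codimension appear. Lemma \ref{lem:free} relies on the codimension growing in steps of two, so a new argument would be needed.

\end{document}
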